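\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{defn}{Definition}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{example}[defn]{Example}
\newtheorem{remark}[defn]{Remark}
\newtheorem{corollary}[defn]{Corollary}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Sim{{\mathbb S}}
\def\C{{\mathcal C}}
\def\MD{{\mathcal D}}
\def\MH{{\mathcal H}}
\def\MI{{\mathcal I}}
\def\ML{{\mathcal L}}
\def\MV{{\mathcal V}}
\def\MX{{\mathcal X}}
\def\ind{{\mathbf 1}}
\def\oG{\overline G}
\def\sm{\setminus}
\def\ve{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\title[Signed Solutions of the Basic Adjoint Relation]{Signed solutions of the basic adjoint relation and the Dai--Harrison conjecture}
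\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 60J60, 60J65; Secondary: 35J25, 60K25, 90B15}
\keywords{Reflected Brownian motion, stationary distribution, basic adjoint relation, signed measures, Liouville theorem, oblique derivative problem, queueing networks}

\begin{document}

\begin{abstract}
Given a drift $b$, a covariance matrix $a$ and a completely-$\mathcal S$ reflection matrix $R$, suppose that the associated reflected Brownian motion in the orthant has a stationary distribution. Dai and Harrison conjectured that an integrable solution of the basic adjoint relation cannot change sign. It is shown that this is true if and only if, for every set $K$ of coordinates, the driftless process with data $(a_K,R_K)$ has no nonconstant harmonic function of growth $O(|x|^s)$ with $s<1$. As a consequence, the conjecture holds in the quadrant and fails on an open set of data in every higher dimension. It can also fail when $R$ is a $\mathcal P$-matrix, and for a fixed $R$ its validity can depend on $a$. In contrast, the conjecture is shown to hold for square integrable solutions whenever the $2\times2$ principal minors of $R$ are nonnegative. This is the form that is needed for the convergence of the Dai--Harrison algorithm.
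\end{abstract}

\maketitle

\section{Introduction}

\subsection{Description of Main Results}

This work determines when the stationary distribution of a reflected Brownian motion is characterized by its adjoint equation alone, without a positivity constraint. Consider the orthant $\oG=\R_+^J$, $J\geq2$, with faces $F_i=\{x\in\oG:x_i=0\}$. A semimartingale reflected Brownian motion (SRBM) moves in the interior like a Brownian motion with drift $b$ and covariance $a$, and is pushed on $F_i$ in the direction of the $i$th column $\gamma^i$ of a matrix $R$. Let
\[
\ML f\doteq\lan b,\nabla f\ran+\frac12\sum_{i,j=1}^Ja_{ij}\frac{\partial^2f}{\partial x_i\partial x_j},
\qquad D_if\doteq\lan\gamma^i,\nabla f\ran .
\]
A stationary distribution $\pi$, together with certain finite measures $\nu_i$ on the faces, satisfies the basic adjoint relation (BAR)
\begin{equation}\label{bar}
\int_{\oG}\ML f\,d\pi+\sum_{i=1}^J\int_{F_i}D_if\,d\nu_i=0,\qquad f\in\C^2_b(\oG).
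\end{equation}
Conversely, the interior part of a \emph{nonnegative} solution is known to be an invariant measure. However, linear methods for solving (\ref{bar}) do not enforce positivity. Dai and Harrison \cite{DH91,DH92} conjectured that positivity is automatic for solutions given by integrable densities, and Dai and Dieker \cite{DD} posed the corresponding problem for finite signed measures.

The first main result, Theorem \ref{thm:main}, gives a necessary and sufficient condition for each of these two statements, for every SRBM that has a stationary distribution. To each set $K$ of coordinates we attach an exponent $\theta_K\in(0,1]$. It is the smallest growth order, truncated at one, of a nonconstant harmonic function of the driftless SRBM in $\R_+^K$ built from the principal submatrices $a_K$ and $R_K$. The conjecture of Dai and Harrison holds if and only if $\theta_K=1$ for all $K$. The version for measures holds if and only if, in addition, no principal minor of $R$ vanishes. In particular, the answer does not depend on the drift. Both statements are always true when $J=2$, and both are false on an open set of data for every $J\geq3$.

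The second result, Theorem \ref{thm:Lq}, shows that slightly more integrability restores uniqueness. If the $2\times2$ principal minors of $R$ are nonnegative, then every solution with locally square integrable boundary densities is a multiple of the stationary one. For locally bounded boundary densities no condition on the minors is needed. Corollary \ref{cor:alg} uses this to remove the conjectural hypothesis from the convergence theorem for the Dai--Harrison algorithm, for all $\mathcal P$-matrices in all dimensions.

The third result, Theorem \ref{thm:P}, shows that the criterion of Theorem \ref{thm:main} cannot be replaced by any condition on $R$ alone. There is a $\mathcal P$-matrix for which the conjecture is true for one covariance matrix and false for another.

\subsection{Motivation and Prior Work}

SRBMs are heavy traffic limits of queueing networks, and their stationary distributions are rarely explicit. The relation (\ref{bar}) was derived by Harrison and Williams \cite{HW}, and is the basis of the numerical method of \cite{DH91,DH92}. The characterization of nonnegative solutions goes back to Echeverr\'{\i}a \cite{Ech} for unconstrained diffusions, to Weiss \cite{Weiss} for smooth domains, and to Dai and Kurtz \cite{DK} for SRBMs. Kang and Ramanan \cite{KR}, whose paper is the starting point of this work, established it for a broad class of reflected diffusions in piecewise smooth domains. They also deduced that a nonnegative integrable solution of the adjoint boundary value problem is a stationary density. Their proof builds a Markov chain out of the given measure, and so it uses positivity in an essential way.

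The closest earlier work on the signed problem is that of Lu and Zhu \cite{LZ}. Using pathwise differentiability of the process, they proved uniqueness when $R$ is a nonsingular $\mathcal M$-matrix. Under an exponential ergodicity assumption, they also showed that uniqueness among measures fails when $R$ has a singular principal submatrix. Their extra solutions put boundary mass on faces of codimension at least two. These solutions therefore do not bear on the conjecture for densities, and the construction does not apply to a generic $R$. Theorem \ref{thm:main} contains both results. We use two ideas from \cite{LZ}: the passage from a resolvent identity to uniqueness (Lemma \ref{lem:res}), and the boundary measures associated with a singular submatrix (Section \ref{subs:end}).

The obstruction found here has a different origin. A harmonic function that is not Lipschitz at an edge gives rise, by duality, to a singular but integrable solution of the adjoint problem. Such a duality is familiar from the theory of elliptic problems in domains with corners \cite{Gri,Kon}, although we do not use results from that theory. The explicit harmonic functions in a wedge come from Varadhan and Williams \cite{VW}. Compact operators that compare two scales were used by Kwon and Williams \cite{KW} and Taylor and Williams \cite{TW} to prove uniqueness in law. Those arguments concern the principal eigenvalue of a positive operator, whereas the present problem is governed by the remaining spectrum.

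\subsection{Outline of the Paper}

Section \ref{sec:srbm} defines SRBMs and solutions of the BAR. The main results are stated in Section \ref{sec:main} and illustrated in Section \ref{sec:ex}. Theorems \ref{thm:main}, \ref{thm:Lq} and \ref{thm:P} are proved in Sections \ref{sec:pf1}, \ref{sec:pf2} and \ref{sec:pf3}, respectively. Several supporting results are proved in the appendices.

\subsection{Notation and Terminology}

Let $\MI=\{1,\dots,J\}$ and $G=(0,\infty)^J$, and let $\MV=\bigcup_{i\neq j}F_i\cap F_j$ be the nonsmooth part of $\partial G$. For nonempty $K\subset\MI$, $a_K$ and $R_K$ denote principal submatrices. When $K$ is fixed we write $x=(x',y)$, with $x'\in\R^K$ and $y\in\R^{K^c}$, and $(v\otimes\phi)(x)=v(x')\phi(y)$. If $K=\MI$, the variable $y$ is absent and $\phi$ is a constant. A square matrix is completely-$\mathcal S$ if each principal submatrix maps some strictly positive vector to a strictly positive vector. It is a $\mathcal P$-matrix if all its principal minors are positive. Every $\mathcal P$-matrix is completely-$\mathcal S$.

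We write $B_r(z)$ for the closed ball, $[u]_{\beta,E}$ for the $\beta$-H\"older seminorm on $E$, and $\C_b^2(\oG)$ for the space of $\C^2$ functions that are bounded on $\oG$ together with their first and second derivatives. Functions may be complex valued. Open subsets of an orthant are understood in the relative topology. Densities and null sets refer to Lebesgue measure on $G$ and to surface measure on $F_i$. The constants $C$ and $c$ may change from line to line.

\section{A Class of Reflected Brownian Motions}\label{sec:srbm}

Throughout, $b\in\R^J$, $a$ is symmetric and positive definite, and $R$ is completely-$\mathcal S$.

\begin{defn}\label{def:srbm}
An SRBM with data $(b,a,R)$ starting from $x\in\oG$ is a continuous adapted $\oG$-valued process of the form
\[
Z(t)=x+bt+W(t)+RY(t),
\]
where $W$ is a driftless Brownian motion with covariance $a$ relative to the underlying filtration, and each $Y_i$ is a continuous adapted nondecreasing process that starts at zero and increases only when $Z\in F_i$.
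\end{defn}

A \emph{fluid path} is a pair of functions $(z,y)$ that satisfies the same conditions with $W=0$. We use the following known facts.

\begin{enumerate}
\item[(P1)] For each $x$ an SRBM exists, and the law $\P_x$ of $(Z,Y)$ is unique. These laws have the strong Markov property \cite{TW}.
\item[(P2)] Almost surely, $\int_0^\infty\ind_\MV(Z)\,dY_i=0$ for every $i$ \cite{RW}.
\item[(P3)] Let $z=\psi+Ry$ be continuous paths, with $z$ and $y$ constrained as in Definition \ref{def:srbm}. On every time interval, the oscillations of $z$ and $y$ are at most $C(R)$ times the oscillation of $\psi$ \cite{BEK,DW95}. In particular, fluid paths are Lipschitz.
\item[(P4)] If $z(t)\to0$ as $t\to\infty$ for every fluid path, then the SRBM has a stationary distribution \cite{DupWil}.
\end{enumerate}

\begin{defn}
A \emph{solution} of the BAR is a family $(\pi,\nu)=(\pi,\nu_1,\dots,\nu_J)$ of finite signed measures on $\oG,F_1,\dots,F_J$ that satisfies (\ref{bar}). It is \emph{proper} if $|\nu_i|(\MV\cap F_i)=0$ for every $i$.
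\end{defn}

Every solution with densities is proper. If $\pi^*$ is a stationary distribution, define
\[
\nu_i^*(E)\doteq\E_{\pi^*}\int_0^1\ind_E(Z)\,dY_i .
\]
By It\^o's formula, $(\pi^*,\nu^*)$ is a solution, which we call the \emph{stationary solution}. It has densities and is unique; see \cite{DH92}, or Lemmas \ref{lem:basic} and \ref{lem:res} below.

\section{Main Results}\label{sec:main}

For nonempty $K\subset\MI$, let $Z^K$ be the SRBM in $\R_+^K$ with data $(0,a_K,R_K)$. A continuous function $u$ on $\R_+^K$ is \emph{$K$-harmonic} if $u(Z^K)$ is a local martingale for every starting point.

\begin{defn}\label{def:theta}
The \emph{Liouville exponent} $\theta_K$ is the infimum of those $s\in[0,1)$ for which there is a nonconstant $K$-harmonic function $u$ with $|u(x)|\leq C(1+|x|)^s$. If there is no such $s$, then $\theta_K\doteq1$.
\end{defn}

Lemma \ref{lem:T} shows that $\theta_K$ is always positive. We now state the first main result.

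\begin{theorem}\label{thm:main}
Suppose that the SRBM with data $(b,a,R)$ has a stationary distribution. The following are equivalent:
\begin{enumerate}
\item[(a)] $\theta_K=1$ for every nonempty $K\subset\MI$;
\item[(b)] every proper solution of the BAR is a multiple of $(\pi^*,\nu^*)$;
\item[(c)] every solution of the BAR that has densities and satisfies $\pi(\oG)=1$ is nonnegative.
\end{enumerate}
If they fail, there is a solution with densities such that $\pi(\oG)=1$ and $\pi$ changes sign. Moreover, all solutions of the BAR are multiples of $(\pi^*,\nu^*)$ if and only if (a) holds and every principal minor of $R$ is nonzero.
\end{theorem}

Statement (c) is the conjecture of Dai and Harrison, and the last sentence answers the question of Dai and Dieker for SRBMs.

The exponents can be computed in several cases. If $|K|=2$, the map $a_K^{-1/2}$ takes the quadrant to a wedge of opening $\xi\in(0,\pi)$. Let $\vartheta_1,\vartheta_2\in(-\pi/2,\pi/2)$ be the angles between the transformed directions of reflection and the inward normals, counted as positive towards the vertex. The completely-$\mathcal S$ condition then reads $\vartheta_1+\vartheta_2<\xi$. The following result is proved in Appendix \ref{app:exp}.

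\begin{prop}\label{prop:exp}
\mbox{}
\begin{enumerate}
\item[1.] If $|K|=1$, then $\theta_K=1$.
\item[2.] If $|K|=2$, then $\theta_K=\min\{1,(\pi+\vartheta_1+\vartheta_2)/\xi\}$. In this case $\theta_K<1$ if and only if $\det R_K<0$.
\item[3.] If the Skorokhod map $\psi\mapsto z$ for $R_K$ is well defined and Lipschitz in the uniform norm, then $\theta_K=1$.
\end{enumerate}
\end{prop}

For solutions with square integrable densities, only the explicit exponents in part 2 play a role.

\begin{theorem}\label{thm:Lq}
Suppose that the SRBM has a stationary distribution. Let $q\in[2,\infty]$, and suppose that $\theta_K>1/q$ whenever $|K|=2$. Then every solution of the BAR for which each $\nu_i$ has a density in $L^q_{\rm loc}(F_i)$ is a multiple of $(\pi^*,\nu^*)$. The hypothesis on the exponents always holds for $q=\infty$. It holds for $q=2$ if $R_{ij}R_{ji}\leq R_{ii}R_{jj}$ for all $i\neq j$, and in particular if $R$ is a $\mathcal P$-matrix.
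\end{theorem}

The extra integrability cannot be dropped, even for $\mathcal P$-matrices.

\begin{theorem}\label{thm:P}
There exist a $6\times6$ $\mathcal P$-matrix $R$, a drift $b$ and a covariance matrix $\tilde a$ with the following properties. The SRBM with data $(b,a,R)$ has a stationary distribution for every $a$. If $a=\tilde a$, every solution of the BAR is a multiple of the stationary one. If $a$ is the identity matrix, statement (c) of Theorem \ref{thm:main} is false.
\end{theorem}

We do not know whether (c) can fail for a $\mathcal P$-matrix when $3\leq J\leq5$.

The last result concerns the algorithm of \cite{DH92}. Let $dx$ denote Lebesgue or surface measure on the disjoint union of $G,F_1,\dots,F_J$, and let $p^*$ be the density of $(\pi^*,\nu^*)$ on this union. Fix a positive integrable reference function $w$ that is bounded on bounded sets. Let $\MH$ be the closure in the real space $L^2(w\,dx)$ of
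\[
\{(\ML f,D_1f,\dots,D_Jf):f\in\C_b^2(\oG)\}.
\]
Choose finite-dimensional subspaces $\MH_1\subset\MH_2\subset\cdots$ of $\MH$ whose union is dense in $\MH$. The algorithm computes the component $\psi_n$ of $\ind_G$ orthogonal to $\MH_n$. Its convergence in \cite{DH92} rests on the condition $p^*/w\in L^2(w\,dx)$, which is needed to state the conclusion, and on the conjecture.

\begin{corollary}\label{cor:alg}
Suppose that the SRBM has a stationary distribution, that $p^*/w\in L^2(w\,dx)$, and that $\theta_K>1/2$ whenever $|K|=2$. Then $\psi_n/\|\psi_n\|^2\to p^*/w$ in $L^2(w\,dx)$.
\end{corollary}

\begin{proof}
Let $r=p^*/w$, which is orthogonal to $\MH$ by (\ref{bar}). If $\psi$ is orthogonal to $\MH$, then $\psi w$ is integrable, is square integrable on bounded sets, and solves the BAR. By Theorem \ref{thm:Lq}, $\MH^\perp$ is therefore spanned by $r$. The inner product of $\ind_G$ and $r$ is $\pi^*(G)=1$. Hence $\psi_n\to r/\|r\|^2$, and the claim follows.
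\end{proof}

\section{Examples}\label{sec:ex}

The first two examples are classes in which the BAR has only the obvious solutions. The third disproves the conjecture.

\begin{example}
{\em Let $J=2$, and suppose that there is a stationary distribution. Then every ball in $G$ has finite mean hitting time (see Appendix \ref{app:pot}), so the SRBM is positive recurrent. In two dimensions this forces $R$ to be a $\mathcal P$-matrix; see \cite{EBY} and \cite[Section 1]{BDH}. By Proposition \ref{prop:exp} and Theorem \ref{thm:main}, every solution of the BAR is a multiple of the stationary one.}
\end{example}

\begin{example}
{\em Suppose that $R$ has unit diagonal and that the matrix of absolute values of the entries of $I-R$ has spectral radius less than one. Each $R_K$ inherits this property. It is therefore nonsingular and has a Lipschitz Skorokhod map \cite{DI,HR}. Thus, if a stationary distribution exists, every solution is a multiple of the stationary one. Up to scaling of the columns, this class contains the $\mathcal M$-matrices treated in \cite{LZ}.}
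\end{example}

\begin{example}\label{ex:counter}
{\em Let $J=3$, let $a$ be arbitrary, and let
\[
R=\begin{pmatrix}1&2&2\\1&1&0\\0&1&1\end{pmatrix},\qquad
b=-\begin{pmatrix}7\\2\\3\end{pmatrix}.
\]
The matrix $R$ is nonnegative with positive diagonal, so it is completely-$\mathcal S$. All its principal minors equal $1$, except that $\det R_{\{1,2\}}=-1$.

Consider a fluid path. At almost every time, $\dot z_i=0$ if $z_i=0$, and $\dot y_i=0$ if $z_i>0$. Since $\dot z_2=-2+\dot y_1+\dot y_2$, we have $\dot y_2\leq2$. Hence $\dot z_3=-3+\dot y_2\leq-1$ when $z_3>0$, so $z_3$ reaches zero and stays there. From then on, $\dot y_2+\dot y_3=3$ and $\dot z_1=-1+\dot y_1$, so $z_1$ reaches zero and stays there. After that, $\dot y_1=1$ and $\dot z_2=-1+\dot y_2$, so the same holds for $z_2$. By (P4) there is a stationary distribution. Since $\theta_{\{1,2\}}<1$, the conjecture is false for these data.

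A small change of $(b,R)$ changes the velocities above only slightly, because $\dot y$ is bounded by (P3). The conjecture is therefore false on a neighborhood of these data. The same argument applies for $J>3$ after adjoining coordinates with normal reflection and drift $-1$.

When $a$ is the identity, $\theta_{\{1,2\}}=\frac32-\frac2\pi\arctan2\approx0.795$. In that case uniqueness fails for integrable densities, but holds for square integrable ones by Theorem \ref{thm:Lq}.}
\end{example}

\section{Proof of Theorem \ref{thm:main}}\label{sec:pf1}

In Section \ref{subs:test} we introduce a class of nonsmooth test functions that contains the resolvents of the process. The left-hand side of (\ref{bar}) extends to this class, and we call the extension the defect of the solution. A solution with zero defect is a multiple of the stationary one (Section \ref{subs:defect}). Near the face $\{x'=0\}$, the defect is controlled by a dilation operator with spectral radius $2^{1-\theta_K}$ (Section \ref{subs:dil}). If this radius is one for every $K$, the defect is shown to vanish by induction on the codimension of the face (Section \ref{subs:remove}). If it exceeds one, an eigenvector of the adjoint operator yields the defect of a new solution (Section \ref{subs:construct}).

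\subsection{Generalized Test Functions}\label{subs:test}

The three lemmas of this section are proved in Appendix \ref{app:test}. The first two apply to any SRBM in an orthant, including $Z^K$. Let
\[
\rho(x)\doteq\min\{1,x_1,\dots,x_J\},
\]
and let $\rho_K$ be the corresponding function on $\R_+^K$.

\begin{lemma}\label{lem:basic}
There exist $C<\infty$ and $\ve_0>0$ with the following properties.
\begin{enumerate}
\item[1.] For $x\in\oG$, $t\leq1$, $\delta>0$ and $i\in\MI$,
\[
\E_x\Big[\sup_{s\leq t}|Z(s)-x|+|Y(t)|\Big]\leq C\sqrt t,\qquad
\E_x\int_0^t\ind_{\{Z_i\leq\delta\}}ds\leq C\delta\sqrt t .
\]
Moreover, $\E_x\int_0^t\rho(Z)^{-\alpha}ds\leq C_\alpha\sqrt t$ for each $\alpha\in(0,1)$.
\item[2.] Under each $\P_x$, the process spends no time in a given null subset of $\oG$, and $\int_0^\infty\ind_E(Z)\,dY_i=0$ for a given null subset $E$ of $F_i$.
\item[3.] Let $z\in\oG$, $r\leq1$ and $\sigma=r^2\wedge\inf\{t:|Z(t)-z|\geq r\}$. The laws of $Z(\sigma)$ under $\P_x$, $x\in\oG\cap B_{r/4}(z)$, dominate a common measure of mass $\ve_0$.
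\end{enumerate}
\end{lemma}

Choose one $\ve_0$ that works for $Z$ and all the processes $Z^K$, and fix $\beta\in(0,1)$ such that $4^{-\beta}>1-\ve_0$.

Let $O\subset\oG$ be open. A \emph{datum} on $O$ is a pair $(g,h)$, $h=(h_1,\dots,h_J)$, of Borel functions such that
\[
\|(g,h)\|_E\doteq\sup_{E\cap G}\rho^{1-\beta}|g|+\sum_i\sup_{E\cap F_i}|h_i|
\]
is finite for every compact $E\subset O$. We write
\[
A_t(g,h)\doteq\int_0^tg(Z)\,ds+\sum_i\int_0^th_i(Z)\,dY_i .
\]

\begin{defn}
A locally bounded Borel function $u$ on $O$ is \emph{admissible} with datum $(g,h)$ if
\begin{equation}\label{dynkin}
u(x)=\E_x\big[u(Z(\sigma))-A_\sigma(g,h)\big],\qquad x\in O,
\end{equation}
whenever $\sigma$ is the minimum of a constant and the exit time from an open set with compact closure in $O$. Admissibility for $Z^K$ is called \emph{$K$-admissibility}.
\end{defn}

For example, a $\C^2$ function $f$ is admissible with datum $(\ML f,Df)$, where $Df=(D_1f,\dots,D_Jf)$.

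\begin{lemma}\label{lem:adm}
Let $u$ be admissible on $O$ with datum $(g,h)$.
\begin{enumerate}
\item[1.] We have $u\in W^{2,p}_{\rm loc}(O\cap G)$ for all $p<\infty$, and $\ML u=g$ almost everywhere. If $E\subset E'\subset O$ are compact and $\dist(E,\oG\sm E')\geq\delta>0$, then
\[
[u]_{\beta,E}+\sup_{E\cap G}\rho^{1-\beta}|\nabla u|\leq C_\delta\Big(\sup_{E'}|u|+\|(g,h)\|_{E'}\Big).
\]
\item[2.] If $\chi$ is smooth, then $\chi u$ is admissible with datum
\[
\big(\chi g+\lan a\nabla\chi,\nabla u\ran+u\ML\chi,\ \chi h+uD\chi\big).
\]
\item[3.] If $b$ is replaced by $0$, then $u$ is admissible with datum $(g-\lan b,\nabla u\ran,h)$, and conversely.
\item[4.] If $u$ is $\C^2$ near $x\in O\cap F_i\sm\MV$ and $h_i$ is continuous at $x$, then $h_i(x)=D_iu(x)$.
\end{enumerate}
\end{lemma}

Thus admissible functions are continuous. By the Markov property, (\ref{dynkin}) then says that $u(Z)-A(g,h)$ is a local martingale until $Z$ leaves $O$. In particular, admissibility is a local property. We identify functions $g$ that agree almost everywhere. Since $g=\ML u$, we speak of the \emph{admissible pair} $(u,h)$, and call $h$ the boundary datum.

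Let $\MD$ be the space of compactly supported admissible functions on $\oG$ that have a $\beta$-H\"older boundary datum. By part 4, applied to the zero function, this datum is unique, and we denote it by $Du$. By parts 1 and 2, $\MD$ is closed under multiplication by smooth functions. Let $\MD^K$ be the corresponding space for $Z^K$.

\begin{lemma}\label{lem:tensor}
Let $O'\subset\R_+^K$ be open, let $O=O'\times\R_+^{K^c}$, and let $\phi\in\C_c^\infty((0,\infty)^{K^c})$.
\begin{enumerate}
\item[1.] If $(v,h)$ is $K$-admissible on $O'$, then $v\otimes\phi$ is admissible on $O$. Its boundary datum is $h_i\otimes\phi+v\otimes D_i\phi$ for $i\in K$, and zero for $i\notin K$.
\item[2.] If $(u,h)$ is admissible on $O$, then the following pair is $K$-admissible on $O'$:
\[
u^\phi\doteq\int u(\cdot,y)\phi(y)\,dy,\qquad
h_i^\phi\doteq\int(h_i\phi+uD_i\phi)(\cdot,y)\,dy,\quad i\in K.
\]
\end{enumerate}
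\end{lemma}

\subsection{The Defect of a Solution}\label{subs:defect}

Let $(\pi,\nu)$ be a solution of the BAR, and let $m=|\pi|+\sum_i|\nu_i|$. For $|K|\geq2$ and $N\geq1$, define
\begin{equation}\label{omega}
\omega_{K,N}(r)\doteq r+\int_{|z|\leq N+2}\min\{1,r/|z'|\}\,m(dz),\qquad0<r\leq1 .
\end{equation}

\begin{lemma}\label{lem:sol}
\mbox{}
\begin{enumerate}
\item[1.] The measure $\pi$ has a density, and $\int\rho^{\beta-1}d|\pi|<\infty$.
\item[2.] Let $|K|\geq2$ and $E_r=\{x\in\oG:|x'|\leq r,\ |y|\leq N\}$. Then, with $C$ independent of $r\leq1$,
\[
\frac1r\int_{E_r}\rho_K(x'/r)^{\beta-1}\,|\pi|(dx)+m(E_r)\leq C\omega_{K,N}(r).
\]
\item[3.] If every principal minor of $R$ is nonzero, then the solution is proper.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma=\int_0^\infty e^{-t}p_t\,dt$, where $p_t$ is the density of $bt+W(t)$. Then $\Gamma(x)+|\nabla\Gamma(x)|\leq C|x|^{1-J}e^{-c|x|}$. For $\psi\in\C_c^\infty(\R^J)$, the function $f(z)=\int\Gamma(x-z)\psi(x)\,dx$ lies in $\C_b^2(\oG)$ and satisfies $f-\ML f=\psi$. By (\ref{bar}),
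\[
\int\psi\,d\pi=\int f\,d\pi+\sum_i\int D_if\,d\nu_i .
\]
Hence $\pi$ has a density $p$, and
\begin{equation}\label{pbound}
|p(x)|\leq C\int|x-z|^{1-J}e^{-c|x-z|}\,m(dz).
\end{equation}
The integral of this kernel over all variables other than $x_i$ is at most $C(1+\log^+(1/|x_i-z_i|))$. This bound is integrable against $x_i^{\beta-1}dx_i$ on $(0,1)$, uniformly in $z$. Part 1 follows.

For part 2, let $k=|K|$. The bound on $m(E_r)$ is immediate. In the first term, substitute (\ref{pbound}). The points with $|z|>N+2$ contribute at most $Cr^{k-1}\leq Cr$. For any other $z$, integration over $y$ bounds the kernel by $C|x'-z'|^{1-k}$. After rescaling $x'$, the contribution of $z$ is at most
\[
C\int_{x'\in\R_+^K,\ |x'|\leq1}\rho_K(x')^{\beta-1}|x'-z'/r|^{1-k}dx' .
\]
This is bounded, by the argument for part 1, and it is at most $C(r/|z'|)^{k-1}$ when $|z'|\geq2r$. This proves part 2.

For part 3, fix $K$ with $|K|\geq2$, a real $\phi\in\C_c^\infty((0,\infty)^{K^c})$ and $v\in(0,\infty)^K$. Choose $w\in\R^K$ with $v^Ta_Kw=0$ and $w^Ta_Kw=v^Ta_Kv$. Then $n=v+\sqrt{-1}\,w$ satisfies $n^Ta_Kn=0$. Apply (\ref{bar}) to
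\[
f_r(x)=r\exp(-n^Tx'/r)\phi(y)
\]
and let $r\downarrow0$. The functions $\ML f_r$ and $D_if_r$ are uniformly bounded, and $\ML f_r\to0$ on $G$. In the limit we obtain $n^TR_K\mu=0$, where $\mu_i=\int_{\{x'=0\}}\phi\,d\nu_i$ for $i\in K$. Taking real parts and varying $v$ gives $R_K\mu=0$, so $\mu=0$. Thus $\nu$ vanishes on $\{0\}\times(0,\infty)^{K^c}$. These sets partition $\MV$.
\end{proof}

By part 1, for every compactly supported admissible pair $(u,h)$ on $\oG$ we can define the \emph{defect}
\begin{equation}\label{defect}
\Delta(u,h)\doteq\int\ML u\,d\pi+\sum_i\int h_i\,d\nu_i .
\end{equation}
For $u\in\MD$ we write $\Delta(u)=\Delta(u,Du)$. The BAR says that $\Delta$ vanishes on compactly supported $\C^2$ functions. The defect of the stationary solution vanishes identically, since it equals $\E_{\pi^*}[u(Z(1))-u(Z(0))]$.

\begin{lemma}\label{lem:res}
Suppose that $\pi^*$ is a stationary distribution. If $\Delta=0$ on $\MD$, then $(\pi,\nu)$ is a multiple of $(\pi^*,\nu^*)$.
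\end{lemma}

\begin{proof}
After subtracting a multiple of the stationary solution, we may assume that $\pi(\oG)=0$. For $g,h_i\in\C_c^\infty(\R^J)$, let
\[
u(x)=\E_x\int_0^\infty e^{-t}\,dA_t(g,h).
\]
This function is bounded by Lemma \ref{lem:basic}. For a bounded stopping time $\sigma$, the strong Markov property and Fubini's theorem give
\[
\E_x\int_0^\sigma u(Z)\,ds=\E_x\int_0^\infty e^{-t}(e^{t\wedge\sigma}-1)\,dA_t
=\E_x[A_\sigma+u(Z(\sigma))]-u(x).
\]
So $u$ is admissible with datum $(u-g,-h)$, and $|\nabla u|\leq C\rho^{\beta-1}$ on $G$ by Lemma \ref{lem:adm}. Let $\chi\in\C_c^\infty(\R^J)$ equal one near the origin. Then $\chi(\cdot/n)u\in\MD$. Letting $n\to\infty$ in $\Delta(\chi(\cdot/n)u)=0$, and using Lemma \ref{lem:sol}(1), we obtain
\begin{equation}\label{resid}
\int(u-g)\,d\pi=\sum_i\int h_i\,d\nu_i .
\end{equation}

With $h=0$ this says that $\pi U=\pi$ for the Markov kernel $U(x,\cdot)=\int_0^\infty e^{-t}\P_x(Z(t)\in\cdot)\,dt$. Hence $\pi^\pm\leq\pi^\pm U$, and equality holds because the total masses agree. For $x\in G$, $U(x,\cdot)$ dominates the resolvent of Brownian motion killed on $\partial G$, which has a positive density on $G$. The mutually singular measures $\pi^+$ and $\pi^-$ therefore cannot both be nonzero. They have the same mass, so $\pi=0$. Now (\ref{resid}) gives $\nu=0$.
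\end{proof}

\subsection{The Dilation Operator}\label{subs:dil}

Fix $K$. Let $B=\{x\in\R_+^K:|x|<1\}$, and let $\ML_K$ be the operator $\ML$ for $Z^K$. Let $\MX$ be the space of $K$-admissible pairs $w=(v,h)$ on $B$ such that $v(0)=0$ and
\[
\|w\|\doteq\sup_B|v|+\|(\ML_Kv,h)\|_B<\infty .
\]
Let $\MX_\beta$ be the subspace on which $\|w\|_\beta\doteq\|w\|+\sum_i[h_i]_{\beta,B\cap F_i}$ is finite. Both are complex Banach spaces, because (\ref{dynkin}) passes to the limit by Lemma \ref{lem:basic}. By Brownian scaling, the operator
\[
T(v,h)\doteq\big(2v(\cdot/2),\,h(\cdot/2)\big)
\]
acts on both spaces.

\begin{lemma}\label{lem:T}
\mbox{}
\begin{enumerate}
\item[1.] The spectrum of $T$ on $\MX$ in $\{|\zeta|>1\}$, and on $\MX_\beta$ in $\{|\zeta|>2^{-\beta}\}$, consists of isolated eigenvalues of finite algebraic multiplicity.
\item[2.] On both spaces, the spectral radius of $T$ is $2^{1-\theta_K}$.
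\item[3.] We have $\theta_K>0$. If $\theta_K<1$, there is a nonzero $K$-harmonic function with $u(tx)=t^\lambda u(x)$ for all $t>0$, where $\re\lambda=\theta_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $T$ replaces $g=\ML_Kv$ by $g(\cdot/2)/2$. It therefore contracts $\sup_B\rho_K^{1-\beta}|g|$, as well as the H\"older seminorm of $h$, by the factor $2^{-\beta}$. For $n\geq1$, it follows that
\begin{align}
\|T^nw\|&\leq2^n\sup_{|x|\leq1/2}|v|+\|w\|,\label{LY}\\
\|T^nw\|_\beta&\leq2^n\sup_{|x|\leq1/2}|v|+\sum_i\sup_{|x|\leq1/2}|h_i|+2^{-n\beta}\|w\|_\beta .\nonumber
\end{align}
By Lemma \ref{lem:adm}(1) and the Arzel\`a--Ascoli theorem, each unit ball is totally bounded for the suprema that appear in the corresponding inequality. Its image under $T^n$ is thus covered by finitely many balls of radius $3$, respectively $3\cdot2^{-n\beta}$. Nussbaum's formula \cite{Nus} states that the essential spectral radius is the limit of the $n$th roots of the infimal radii of such covers. This proves part 1. The argument is that of Hennion \cite{Hen}.

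Let $\varrho$ be the spectral radius on either space. Linear functions are fixed by $T$, so $\varrho\geq1$. Suppose that $u$ is nonconstant and $K$-harmonic, with $u(0)=0$ and $|u|\leq C(1+|x|)^s$. The elements $w_n=(2^{-n}u(2^n\cdot),0)$ satisfy $Tw_{n+1}=w_n$ and $\|w_n\|\leq C2^{-n(1-s)}$, and they are nonzero for large $n$. Hence $\varrho\geq2^{1-s}$. This shows that $\varrho\geq2^{1-\theta_K}$, which proves the lemma if $\varrho=1$.

If $\varrho>1$, there is an eigenvalue $\zeta$ with $|\zeta|=\varrho$. Since $T$ does not increase $\|(\ML_Kv,h)\|_B$, every eigenvector has datum zero. The eigenspace is finite dimensional and is preserved by the commuting dilations $v\mapsto v(t\,\cdot)$, $0<t\leq1$. These have a common eigenvector $v$. Its eigenvalue is a continuous multiplicative function of $t$, and so has the form $t^\lambda$, with $2^{1-\lambda}=\zeta$. Since $v$ is continuous and $v(0)=0$, we have $\re\lambda>0$. The homogeneous extension of $v$ to $\R_+^K$ is $K$-harmonic by scaling. Thus $\theta_K\leq\re\lambda=1-\log_2\varrho\leq\theta_K$, which proves parts 2 and 3.
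\end{proof}

\subsection{Removal of the Edges}\label{subs:remove}

The next result is the main step in the proofs of both uniqueness theorems.

\begin{prop}\label{prop:remove}
Let $(\pi,\nu)$ be a proper solution. Suppose that for each $K$ with $|K|\geq2$ one of the following holds:
\begin{enumerate}
\item[(i)] $\theta_K=1$;
\item[(ii)] there is $s>1-\theta_K$ such that $\omega_{K,N}(r)=O(r^s)$ as $r\downarrow0$, for every $N$.
\end{enumerate}
Then $\Delta=0$ on $\MD$.
\end{prop}

\begin{proof}
Let $O_k$ be the open set of points of $\oG$ with at most $k$ zero coordinates. We show by induction on $k$ that $\Delta(u)=0$ when $u\in\MD$ and $\supp u\subset O_k$. For $k=0$ this follows by mollifying $u$, because $\ML u$ is bounded and $\pi$ has a density. Let $k\geq1$, and assume the statement for $k-1$.

By a partition of unity, we may assume that $\supp u\subset B\times Q$. Here $B\subset\R_+^K$ is as above, $|K|\leq k$, and $Q$ is an open cube with closure in $(0,\infty)^{K^c}$. If $|K|<k$, then $B\times Q\subset O_{k-1}$. So assume that $|K|=k$.

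\smallskip
\noindent{\em Claim 1.} It suffices to consider $u=v\otimes\phi$, where $v\in\MD^K$, $\supp v\subset B$ and $\phi\in\C_c^\infty(Q)$.

\noindent{\em Proof of Claim 1.} There is nothing to prove if $K=\MI$. Otherwise, choose $\psi\in\C_c^\infty(Q)$ with $\psi(y)=1$ near $\supp u$. Let $S_n$ denote the $n$th Fej\'er mean in the variable $y\in Q$, and let $u_n=\psi S_nu$. By Lemma \ref{lem:tensor}(2), the Fourier coefficients of $u$ lie in $\MD^K$. So $u_n$ is a finite sum of products of the stated form. Applying the formulas of Lemma \ref{lem:tensor} to each Fourier mode gives
\[
D_iu_n=\psi S_nD_iu+(S_nu)D_i\psi,
\]
which converges uniformly to $D_iu$. In $G$ we have
\[
\ML u_n=\psi S_n\ML u+\lan a\nabla\psi,S_n\nabla u\ran+(S_nu)\ML\psi .
\]
This converges to $\ML u$ in Lebesgue measure. It is bounded by $C\rho_K(x')^{\beta-1}$, because the Fej\'er kernel is a probability density. By Lemma \ref{lem:sol}(1) and dominated convergence, $\Delta(u_n)\to\Delta(u)$.

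\smallskip
\noindent{\em Claim 2.} If $k=1$, then $\Delta(v\otimes\phi)=0$.

\noindent{\em Proof of Claim 2.} Here $v$ is a function of one variable and $|v''(t)|\leq Ct^{\beta-1}$, so $v\in\C^1[0,1]$. Choose smooth functions $v_n$ with $v_n(0)=v(0)$, $v_n'(0)=v'(0)$, $|v_n''(t)|\leq Ct^{\beta-1}$ and $v_n''\to v''$ almost everywhere. Multiply them by a fixed cutoff that equals one near $\supp v\cup\{0\}$. Then $v_n\to v$ in $\C^1$. Passing to the limit in (\ref{dynkin}) shows that $v$ has the same boundary datum as $v_n$. Hence $\Delta(v\otimes\phi)=\lim_n\Delta(v_n\otimes\phi)=0$.

\smallskip
\noindent{\em Claim 3.} If $k\geq2$, then $\Delta(v\otimes\phi)=0$.

\noindent{\em Proof of Claim 3.} Choose a smooth $\chi$ with compact support in $B$ that equals one near $\supp v\cup\{0\}$, and $N\geq1$ such that $|y|\leq N$ on $Q$. Identify an element of $\MX_\beta$ with its first component $f$, and define
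\[
\ell_n(f)\doteq\Delta\big(2^{-n}(\chi f)(2^n\cdot)\otimes\phi\big),\qquad f\in\MX_\beta,\ n\geq0 .
\]
The test functions in $\ell_n(f)$ and $\ell_{n+1}(Tf)$ differ by
\[
2^{-n}\big[\chi(2^nx')-\chi(2^{n+1}x')\big]f(2^nx')\phi(y).
\]
This function vanishes near $\{x'=0\}$, so its support lies in $O_{k-1}$. By the induction hypothesis,
\begin{equation}\label{recur}
\ell_{n+1}\circ T=\ell_n,\qquad\text{and hence}\qquad\ell_0=\ell_n\circ T^n .
\end{equation}

Let $r=2^{-n}$ and $\|f\|_\beta\leq1$. By Lemma \ref{lem:adm}, $|\nabla(\chi f)|+|\ML_K(\chi f)|\leq C\rho_K^{\beta-1}$. Thus the test function $\tilde f$ in $\ell_n(f)$ is supported in $E_r$ and satisfies
\[
|\ML\tilde f(x)|\leq Cr^{-1}\rho_K(x'/r)^{\beta-1},\qquad|D_i\tilde f|\leq C .
\]
Lemma \ref{lem:sol}(2) now gives
\begin{equation}\label{elln}
\|\ell_n\|\leq C\omega_{K,N}(2^{-n}).
\end{equation}

In case (ii), (\ref{recur}), (\ref{elln}) and Lemma \ref{lem:T}(2) imply that $\|\ell_0\|\leq C2^{-ns}\|T^n\|\to0$, so $\ell_0=0$.

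In case (i), note that $m(\{x'=0\})=0$ because the solution is proper. So $\|\ell_n\|\to0$, by (\ref{omega}) and (\ref{elln}). By Lemma \ref{lem:T}, $\MX_\beta$ is the direct sum of two closed $T$-invariant subspaces. On the first, $T$ has spectral radius less than one, so $\ell_0$ vanishes there by (\ref{recur}). The second is finite dimensional, and all eigenvalues of $T$ on it have modulus one. On this subspace, $\ell_0\circ T^{-n}=\ell_n\to0$. But a matrix whose eigenvalues all have modulus one has no nonzero orbit that tends to zero. Hence $\ell_0=0$ in this case too.

Finally, $v-v(0)\in\MX_\beta$ and $v=\chi\cdot(v-v(0))+v(0)\chi$. Therefore
\[
\Delta(v\otimes\phi)=\ell_0(v-v(0))+v(0)\Delta(\chi\otimes\phi)=0 .
\]
This completes the induction. Since $O_J=\oG$, the proposition follows.
\end{proof}

\subsection{Construction of Signed Solutions}\label{subs:construct}

In this section and the next we assume that there is a stationary distribution. Let $\Theta$ be the closed unit ball centered at $(4,\dots,4)$. The following lemma provides a potential kernel for the recurrent process. It is proved in Appendix \ref{app:pot}.

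\begin{lemma}\label{lem:pot}
There are a probability measure $\eta$ on $\Theta$ and finite signed measures $(\pi_x,\nu_x)$ with densities, depending measurably on $x\in\oG$, with the following properties. For a datum with $\|(g,h)\|_{\oG}<\infty$, write
\[
\Pi(g,h)(x)=\int g\,d\pi_x+\sum_i\int h_i\,d\nu_{x,i}.
\]
\begin{enumerate}
\item[1.] $\int\rho^{\beta-1}d|\pi_x|+\sum_i|\nu_{x,i}|(F_i)$ is locally bounded in $x\in\oG$.
\item[2.] $\Pi(g,h)$ is admissible on $\oG\sm\Theta$ with datum $(-g,-h)$.
\item[3.] If $u$ is bounded and admissible on $\oG$ with datum $(g,h)$, then $\Pi(g,h)=\int u\,d\eta-u$.
\end{enumerate}
\end{lemma}

\begin{prop}\label{prop:construct}
If $\theta_K<1$ for some $K$, then the BAR has a solution with densities such that $\pi(\oG)=1$ and $\pi$ changes sign.
\end{prop}

\begin{proof}
By Lemma \ref{lem:T}, the operator $T$ on $\MX$ has an isolated eigenvalue $\zeta$ of finite multiplicity with $|\zeta|>1$. Hence there is a nonzero $\ell\in\MX^*$ with $\ell\circ T=\zeta\ell$. Fix $\phi\in\C_c^\infty((0,\infty)^{K^c})$ with integral one. The set $O=\{x\in\oG:|x'|<2\}$ is disjoint from $\Theta$. For a pair $(u,h)$ that is admissible on $O$, use Lemma \ref{lem:tensor}(2) to define
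\[
\Lambda(u,h)\doteq\ell\big(u^\phi-u^\phi(0),h^\phi\big).
\]
This functional has three properties.

First, let $E\subset O$ be a compact neighborhood of $\overline B\times\supp\phi$. Since $\ell=\zeta^{-n}\ell\circ T^n$, (\ref{LY}) and Lemma \ref{lem:adm} give
\begin{equation}\label{Lbound}
|\Lambda(u,h)|\leq C|\zeta|^{-n}\Big(2^n\sup_E|u|+\|(\ML u,h)\|_E\Big),\qquad n\geq1 .
\end{equation}
So $\Lambda$ tends to zero along any sequence for which $u\to0$ uniformly on $E$ and the data remain bounded.

Second, $\Lambda(f,Df)=0$ for $f\in\C^2_b(\oG)$. Indeed, $f^\phi$ is Lipschitz, so the corresponding element $w$ of $\MX$ has a bounded orbit under $T$, and $\ell(w)=\zeta^{-n}\ell(T^nw)\to0$.

Third, $\Lambda$ is nonzero on some compactly supported admissible pair. To see this, take $w=(v,h)$ with $\ell(w)\neq0$. Let $u=(\chi v)\otimes\psi$, where the cutoffs $\chi$ and $\psi$ equal one near $0$ and near $\supp\phi$, respectively. Give $u$ the boundary datum provided by Lemmas \ref{lem:adm} and \ref{lem:tensor}. Since $\int\phi=1$ and $\int D_i\phi=0$, the resulting element of $\MX$ agrees with $w$ near the origin. The two elements then have the same image under $T^n$ for large $n$, so $\Lambda$ takes the value $\ell(w)$ on this pair.

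Now, for data with $\|(g,h)\|_{\oG}<\infty$, define
\[
\Phi(g,h)\doteq\Lambda\big(\Pi(g,h),-h\big).
\]
Suppose that a sequence of data is bounded in norm and tends to zero almost everywhere. By Lemma \ref{lem:pot}, the functions $\Pi(g,h)$ are locally uniformly bounded and tend to zero pointwise. By Lemma \ref{lem:adm}(1), they do so uniformly on $E$. Hence $\Phi(g,h)\to0$, by (\ref{Lbound}). It follows that the values of $\Phi$ on indicator functions define countably additive complex measures $(\pi,\nu)$ that vanish on null sets, and that
\begin{equation}\label{Phi}
\Phi(g,h)=\int g\,d\pi+\sum_i\int h_i\,d\nu_i
\end{equation}
for bounded $g$ and $h$.

If $(u,h)$ is as in Lemma \ref{lem:pot}(3), then $\Phi(\ML u,h)=-\Lambda(u,h)$. By the second property, the real and imaginary parts of $(\pi,\nu)$ solve the BAR. Lemma \ref{lem:sol}(1) and truncation of $g$ then extend (\ref{Phi}) to all data of finite norm. The defect of $(\pi,\nu)$ is therefore $-\Lambda$, which is nonzero by the third property. Consequently, either the real or the imaginary part is not a multiple of the stationary solution.

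Subtracting a multiple of the stationary solution from that part, we obtain a nonzero real solution $(\tilde\pi,\tilde\nu)$ with densities and with $\tilde\pi(\oG)=0$. Here $\tilde\pi\neq0$. Otherwise, (\ref{bar}) with $f(x)=x_i\psi(x)$, for $\psi\in\C_c^\infty(\R^J)$ vanishing near the other faces, would give $\tilde\nu_i=0$ for every $i$. For large $t$, the solution $(\pi^*,\nu^*)+t(\tilde\pi,\tilde\nu)$ has the required properties.
\end{proof}

\subsection{Completion of the Proof}\label{subs:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:remove} and Lemma \ref{lem:res} show that (a) implies (b). Clearly (b) implies (c). Proposition \ref{prop:construct} shows that (c) implies (a), and provides the solution that changes sign. If (a) holds and all principal minors are nonzero, then all solutions are proper by Lemma \ref{lem:sol}(3), and so they are multiples of the stationary one.

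It remains to find a solution that is not proper when some $R_K$ is singular. We follow \cite{LZ}, with Lemma \ref{lem:pot} in place of their ergodicity assumption. The diagonal of $R$ is positive, so $|K|\geq2$. Let $v\neq0$ satisfy $R_Kv=0$, and let $\phi\in\C_c^\infty((0,\infty)^{K^c})$ be real and nonzero. Define $\bar\nu_i=v_i\,\delta_0(dx')\phi(y)\,dy$ for $i\in K$, and $\bar\nu_i=0$ otherwise. The vector $\sum_{i\in K}v_i\gamma^i$ is tangent to $\{x'=0\}$. Integration by parts in $y$ therefore gives
\[
\sum_i\int D_if\,d\bar\nu_i=\int f\,d\mu,
\]
where $\mu$ is a compactly supported finite signed measure of total mass zero. By Lemma \ref{lem:pot}(3), $(0,\bar\nu)+\int(\pi_x,\nu_x)\,\mu(dx)$ solves the BAR. On $\MV$ its boundary part equals $\bar\nu$, so it is not proper.
\end{proof}

\section{Proof of Theorem \ref{thm:Lq}}\label{sec:pf2}

The solution is proper, so by Lemma \ref{lem:res} it suffices to verify condition (ii) of Proposition \ref{prop:remove}. Fix $N$ and $K$ with $k=|K|\geq2$. For $t\leq1$, let $E'_t=\{z\in\oG:|z'|\leq t,\ |z|\leq N+2\}$. Since $\omega_{K,N+2}$ is bounded, Lemma \ref{lem:sol}(2) gives $|\pi|(E'_t)\leq Ct$. The surface measure of $E'_t\cap F_i$ is at most $Ct^{k-1}$. By H\"older's inequality,
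\[
m(E'_t)\leq Ct^{s_0},\qquad s_0\doteq\min\{1,(k-1)(1-1/q)\}.
\]
Summing over dyadic values of $|z'|$ in (\ref{omega}), we obtain $\omega_{K,N}(r)=O(r^s)$ for every $s<s_0$.

It remains to check that $s_0>1-\theta_K$. If $k\geq3$, then $s_0=1$ because $q\geq2$, and $\theta_K>0$ by Lemma \ref{lem:T}. If $k=2$, then $s_0=1-1/q$, and the inequality is the hypothesis of the theorem. The last two assertions follow from Lemma \ref{lem:T}(3) and Proposition \ref{prop:exp}(2). \qed

\section{Proof of Theorem \ref{thm:P}}\label{sec:pf3}

We perturb a product of three planar processes, each of which has a linear harmonic function, and determine whether the degrees of these functions move above or below one.

Group the six coordinates into three blocks $\{(k,+),(k,-)\}$, $k=1,2,3$. Let $\ind_k$ and $e_k$ be the vectors with entries $(1,1)$ and $(1,-1)$, respectively, in block $k$ and zeros elsewhere. Let $d_k(x)=\lan e_k,x\ran$. Define
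\[
R^\ve\doteq\sum_k\ind_k\ind_k^T+\ve\sum_{k,l}H_{kl}\,e_ke_l^T,\qquad
H\doteq\begin{pmatrix}1&3&0\\0&1&3\\3&0&1\end{pmatrix}.
\]
The $\mathcal P$-matrix $H$ appears, for a different purpose, in \cite{BEK}. For a set $K$ of coordinates, let $L=L(K)$ be the set of blocks contained in $K$. The symmetric matrix $R^0_K$ has kernel spanned by $e_k$, $k\in L$, and the product of its nonzero eigenvalues is $2^{|L|}$. Hence
\[
\det R^\ve_K=(4\ve)^{|L|}\big(\det H_L+O(\ve)\big),
\]
where $\det H_\emptyset=1$. So $R^\ve$ is a $\mathcal P$-matrix for small $\ve>0$. The matrix $R^0$ is completely-$\mathcal S$. Let $a$ be block diagonal, with unit diagonal and with correlation $-\cos\xi_k$ in block $k$, where $\xi_k\in(0,\pi)$. Put
\[
\kappa_k\doteq\tan(\xi_k/2)/\xi_k .
\]

\begin{prop}\label{prop:pert}
Fix $K$ and $a$, and let $\theta_K^\ve$ be the Liouville exponent for $R^\ve$. If $L$ is empty, or if all eigenvalues of $(H_{kl}\kappa_l)_{k,l\in L}$ have positive real part, then $\theta_K^\ve=1$ for all small $\ve>0$. If some eigenvalue has negative real part, then $\theta^\ve_K<1$ for all small $\ve>0$.
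\end{prop}

\begin{proof}
In this proof $Z$ is the SRBM with data $(0,a_K,R_K^\ve)$, for small $\ve\geq0$. Let $s(x)=\sum_{i\in K}x_i$ and $\Sim=\{x\in\R_+^K:s(x)=1\}$. Let $\tau_n$ be the hitting time of $2^n\Sim$, and let $\tau=\tau_0$. For $x\in\Sim$, define
\[
Q_\ve f(x)\doteq\E_{x/2}[f(Z(\tau))],\qquad y_i^\ve(x)\doteq\E_{x/2}[Y_i(\tau)],
\]
with the convention that $y_i^\ve=0$ for $i\notin K$.

The constant in (P3) can be chosen uniformly in small $\ve$: regard $(R^\ve_K-R^0_K)y$ as part of $\psi$, and absorb its oscillation. The constants in Lemmas \ref{lem:basic} and \ref{lem:adm}(1), including $\beta$, can therefore also be chosen uniformly.

\smallskip
\noindent{\em Claim 1.} The operators $Q_\ve$ are compact on the H\"older space $\C^{\beta/2}(\Sim)$. As $\ve\to0$, $Q_\ve\to Q_0$ in operator norm, and $y_i^\ve\to y_i^0$ in this space.

\noindent{\em Proof of Claim 1.} The column sums of $R_K^\ve$ are at least $1/2$. So $s(Z)$ is a Brownian motion plus a nondecreasing process that dominates $\frac12\sum_iY_i$. It follows that $\tau$ has an exponential tail and that $Y(\tau)$ is bounded in $L^2$, uniformly in $\ve$ and in starting points with $s<1$. It also follows that $s(Z)$ exceeds one immediately after $\tau$, so that $\tau$ is an almost surely continuous functional of the path.

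By (P3), the laws of $(W,Z,Y)$ are tight. Every limit point as $\ve\to0$ satisfies Definition \ref{def:srbm} for $R_K^0$, so the laws converge by (P1). Hence $y_i^\ve\to y_i^0$ pointwise, and $Q_\ve f\to Q_0f$ pointwise for continuous $f$.

The functions $\E_x[f(Z(\tau))]$ and $\E_x[Y_i(\tau)]$ are admissible on $\{s<1\}$, with constant data. By Lemma \ref{lem:adm}(1), the $y_i^\ve$ are bounded in $\C^\beta(\Sim)$, and the maps $Q_\ve:\C(\Sim)\to\C^\beta(\Sim)$ are uniformly bounded. This gives compactness, and shows that both limits are uniform on $\Sim$. The second limit is also uniform over $f$ in the unit ball of $\C^{\beta/2}(\Sim)$, which is compact in $\C(\Sim)$. The claim follows by interpolation between $\C(\Sim)$ and $\C^\beta(\Sim)$.

\smallskip
\noindent{\em Claim 2.} We have $\theta_K^\ve<1$ if and only if $Q_\ve$ has an eigenvalue with $1/2<|\zeta|<1$.

\noindent{\em Proof of Claim 2.} A harmonic function that is homogeneous of degree $\lambda$ restricts to an eigenfunction with eigenvalue $2^{-\lambda}$. With Lemma \ref{lem:T}(3), this gives one implication. Conversely, let $f$ lie in the generalized eigenspace of an eigenvalue $\zeta\neq0$. The operator $Q_\ve$ is invertible on this space. By scaling and the strong Markov property,
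\begin{equation}\label{ext}
u(x)\doteq\E_x\big[(Q_\ve^{-n}f)(2^{-n}Z(\tau_n))\big],\qquad s(x)\leq2^n,
\end{equation}
does not depend on $n\geq0$. The function $u$ is harmonic, equals $f$ on $\Sim$, and is $O(|x|^\alpha)$ at infinity for every $\alpha>\log_2(1/|\zeta|)$. It is nonconstant if $f\neq0$ and $\zeta\neq1$. This gives the other implication.

\smallskip
\noindent{\em Claim 3.} The generalized eigenspaces of $Q_0$ with $|\zeta|\geq1/2$ together span the same space as the functions $1$ and $d_k$, $k\in L$.

\noindent{\em Proof of Claim 3.} Let $\ve=0$. Then $Q_01=1$ and $Q_0d_k=d_k/2$. By (\ref{ext}), it suffices to show that a harmonic function $u$ that is $O(|x|^\alpha)$ for every $\alpha>1$ is a combination of these functions.

In a block $k\in L$, both directions of reflection equal $\ind_k$. So in this block $Z=X+\ind_k\Xi$, where $X=x+W$ and
\[
\Xi(t)=\sup_{t'\leq t}\big(\min\{X_{k,+}(t'),X_{k,-}(t')\}\big)^- .
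\]
For $c>0$, the process started at $x+c\ind_k$ with the same $W$ is obtained by replacing $\Xi$ by $\max\{c,\Xi\}$. The two processes agree once the $k$th block of $X+c\ind_k$ has hit the boundary of the quadrant. This is the exit time of a planar Brownian motion from a wedge of opening $\xi_k$. By \cite{Spi} it has finite moments of all orders less than $\pi/(2\xi_k)$, a number that exceeds $1/2$. By the martingale property at time $t$, (P3) and H\"older's inequality, there is $p>1/2$ such that
\[
|u(x+c\ind_k)-u(x)|\leq Ct^{\alpha/2-p},\qquad t\geq1,
\]
for each $\alpha>1$, with $C$ independent of $t$. Taking $\alpha<2p$ and $t\to\infty$ shows that $u$ is invariant in the direction $\ind_k$.

Thus $u$ is a function of the variables $d_k$, $k\in L$, and of the unpaired coordinates of $K$. The former evolve as Brownian motions and the latter as one-dimensional reflected Brownian motions, all independent. After even reflection in the unpaired coordinates and a rescaling of the $d_k$, $u$ is a classical entire harmonic function of subquadratic growth. It is therefore affine. Being even, it does not depend on the unpaired coordinates. This proves Claim 3.

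\smallskip
Let $P_\ve$ be the Riesz projection of $Q_\ve$ for a small circle around $1/2$. By Claims 1 and 3 and the stability of isolated eigenvalues \cite[Chapter IV]{Kato}, $P_\ve\to P_0$ in norm. Moreover, for small $\ve$ the spectrum of $Q_\ve$ consists of the simple eigenvalue $1$, of $|L|$ eigenvalues inside the circle, and of a part contained in $\{|\zeta|<1/2\}$. The functions $P_\ve d_k$, $k\in L$, form a basis of the range of $P_\ve$, and $P_0(Q_0-\frac12)=0$. Since $e_k^TR^\ve=2\ve\sum_lH_{kl}e_l^T$, optional stopping gives
\begin{equation}\label{first}
Q_\ve d_k=\tfrac12d_k+2\ve\sum_{l=1}^3H_{kl}\big(y^\ve_{l,+}-y^\ve_{l,-}\big),\qquad k\in L .
\end{equation}

We now compute $P_0(y^0_{l,+}-y^0_{l,-})$. If $i$ is an unpaired coordinate, then $y_i^0=(Q_0-\frac12)x_i$, so $P_0y_i^0=0$. For $l\in L$, define
\[
z=\frac{x_{l,+}+x_{l,-}}{2\sin(\xi_l/2)}+\sqrt{-1}\,\frac{d_l(x)}{2\cos(\xi_l/2)},\qquad
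w(x)=\frac{2\sin(\xi_l/2)}{\xi_l}\im(z\log z).
\]
In the coordinate $z$, the covariance of the block is the identity, and the face $(l,\pm)$ is the ray $\arg z=\mp\xi_l/2$. The derivative of $w$ along $\ind_l$ is $2\arg z/\xi_l$, which equals $\mp1$ on that face. So $w(Z)+Y_{l,+}-Y_{l,-}$ is a martingale when $\ve=0$. To justify It\^o's formula at $z=0$, replace $z$ by $z+\delta$, let $\delta\downarrow0$ and use (P2). Since $w(x/2)=\frac12w(x)-\frac12(\log2)\kappa_ld_l(x)$, we obtain
\[
y^0_{l,+}-y^0_{l,-}=w(\cdot/2)-Q_0w=(\tfrac12-Q_0)w-\tfrac12(\log2)\kappa_ld_l .
\]
Hence $P_0(y^0_{l,+}-y^0_{l,-})=-\frac12(\log2)\kappa_ld_l$.

Apply $P_\ve$ to (\ref{first}). In the basis $P_\ve d_k$, the operator $Q_\ve$ is then represented by the transpose of
\[
\tfrac12I-\ve(\log2)(H_{kl}\kappa_l)_{k,l\in L}+o(\ve).
\]
Its eigenvalues have moduli $\frac12-\ve(\log2)\re\mu+o(\ve)$, where $\mu$ runs over the eigenvalues of $(H_{kl}\kappa_l)_{k,l\in L}$. The proposition now follows from Claim 2.
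\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:P}]
If $a$ is the identity, then $\kappa_k=2/\pi$ for all $k$. The matrix $H$ has the eigenvalue $1+3e^{2\pi\sqrt{-1}/3}$, whose real part is $-1/2$. So $\theta^\ve_\MI<1$ for small $\ve>0$.

Define $\tilde a$ by taking $\xi_1=\xi_2=\pi/2$ and choosing $\xi_3$ so that $\kappa_3=12\kappa_1$. If $L$ has one or two elements, then $(H_{kl}\kappa_l)_{k,l\in L}$ is triangular with positive diagonal. If $L$ has three elements, the numbers $-\mu/\kappa_1$ are the roots of
\[
(t+1)^2(t+12)+27\cdot12=t^3+14t^2+25t+336 .
\]
Since $14\cdot25>336$, the Routh--Hurwitz criterion shows that all the roots have negative real part. So, for $\tilde a$, we have $\theta_K^\ve=1$ for all $K$ when $\ve$ is small. Fix an $\ve>0$ for which both conclusions hold and $R=R^\ve$ is a $\mathcal P$-matrix.

By Theorem \ref{thm:main}, it remains to choose $b$ so that (P4) applies. We use a drift with separated scales, as in \cite{GCDG}. Number the coordinates from $1$ to $6$, and let $b=-Rv$ with $v_j=N^j$. For a fluid path, let $S=\{i:z_i=0\}$. At almost every time, $\dot z_S=0$ and $\dot y_{S^c}=0$. Since $\dot z=R(\dot y-v)$, this gives
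\[
\dot z_{S^c}=-(R/R_S)v_{S^c},
\]
where $R/R_S$ is the Schur complement. Its diagonal entries $\det R_{S\cup\{j\}}/\det R_S$ are positive. So, if $N$ is large, $\dot z_j\leq-1$ when $j$ is the largest element of $S^c$. The coordinates $z_6,z_5,\dots,z_1$ therefore reach zero in turn and stay there.
\end{proof}

\appendix

\section{Proofs of Lemmas \ref{lem:basic}, \ref{lem:adm} and \ref{lem:tensor}}\label{app:test}

\begin{proof}[Proof of Lemma \ref{lem:basic}]
The first bound in part 1 follows from (P3). For the second, choose $\psi\in\C^2(\R_+)$ with $\psi'(0)=0$ and $\ind_{[0,\delta]}\leq\psi''\leq\ind_{[0,2\delta]}$. Then $|\psi'|\leq2\delta$, and It\^o's formula gives
\[
\frac{a_{ii}}2\E_x\int_0^t\psi''(Z_i)\,ds\leq C\delta\,\E_x\big[|Z(t)-x|+t+|Y(t)|\big]\leq C\delta\sqrt t .
\]
The third bound follows by summing the second over $\delta=2^{-n}$.

In particular, $Z$ spends no time on $\partial G$. In $G$ it moves as a Brownian motion with drift, which gives the first assertion of part 2. For the second, we may assume by (P2) that $E\subset F_i\sm\MV$. Each positive time at which $Z\in E$ lies in an interval $[t_0,t_1)$, where $t_0$ is rational and $t_1$ is the first time from $t_0$ on at which some $Z_j$, $j\neq i$, vanishes. On this interval, $Y_i-Y_i(t_0)$ is given by the one-dimensional Skorokhod formula, in terms of $Z(t_0)$ and the increments of $W_i$. The other coordinates of $Z$ equal a function of the same quantities plus an independent nondegenerate $(J-1)$-dimensional Brownian motion. Continue these formulas beyond $t_1$, and condition on $Z(t_0)$ and $W_i$. Fubini's theorem then shows that $\int_{t_0}^{t_1}\ind_E(Z)\,dY_i=0$ almost surely.

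For part 3, let $E=\{y\in B_{r/2}(z):\min_iy_i\geq\delta r\}$. By part 1, we can choose first $\eta\in(0,1/2)$ and then $\delta\in(0,1/2)$, independently of $z$ and $r$, so that each of the events
\[
\Big\{\sup_{t\leq\eta r^2}|Z(t)-x|\geq r/4\Big\},\qquad
\Big\{\min_iZ_i(t)<\delta r\text{ for all }t\leq\eta r^2\Big\}
\]
has probability at most $1/4$, and so that $E$ has volume at least $cr^J$. With probability at least $1/2$, the process then reaches $E$ by time $\sigma\wedge\eta r^2$. The set $E$ is convex, and its open $\delta r$-neighborhood lies in the interior of $G\cap B_r(z)$. So, for times in $[r^2/2,r^2]$, the transition density of Brownian motion with drift $b$, killed on leaving $G\cap B_r(z)$, is at least $cr^{-J}$ on $E\times E$. By the strong Markov property, the law of $Z(\sigma)$ dominates a fixed multiple of the uniform distribution on $E$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:adm}]
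We may assume that $u$ is real. For $z\in E$ and $r<\delta\wedge1$, apply (\ref{dynkin}) with the stopping time of Lemma \ref{lem:basic}(3). Together with Lemma \ref{lem:basic}(1), this gives
\[
\osc_{\oG\cap B_{r/4}(z)}u\leq(1-\ve_0)\osc_{\oG\cap B_r(z)}u+Cr\|(g,h)\|_{E'} .
\]
Since $4^{-\beta}>\max\{1-\ve_0,1/4\}$, iteration yields the H\"older bound. On a ball with closure in $O\cap G$, (\ref{dynkin}) represents $u$ as an $\ML$-harmonic function minus the Green potential of the bounded function $g$. Hence $u\in W^{2,p}_{\rm loc}$ and $\ML u=g$. The interior estimate
\[
|\nabla u(x)|\leq C\Big(r^{-1}\osc_{B_r(x)}u+r\sup_{B_r(x)}|g|\Big),
\]
with $r=(\delta\wedge1)\rho(x)/2$, completes the proof of part 1.

Let $M=u(Z)-A(g,h)$. While $Z\in G$, the It\^o--Krylov formula gives $dM=\lan\nabla u(Z),dW\ran$. Also, $\int\ind_{\partial G}(Z)\,dW=0$, because $Z$ spends no time on $\partial G$. The covariation of $M$ and $W$ is therefore $\int a\nabla u(Z)\,ds$. Part 2 now follows from the product formula for semimartingales. Part 3 follows from Girsanov's theorem and uniqueness in law.

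For part 4, start the process at $x$. For small times, $\int(h_i-D_iu)(Z)\,dY_i$ is a continuous local martingale of finite variation, so it vanishes. Since $Y_i(t)>0$ for all $t>0$, continuity at $x$ gives $h_i(x)=D_iu(x)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tensor}]
By Lemma \ref{lem:adm}(3), we may assume that $b=0$. Using independent noise, extend the Brownian motion that drives $Z^K$ to a Brownian motion $W$ with covariance $a$. Define a process in $\R_+^K\times\R^{K^c}$ by
\[
\tilde Z=\big(Z^K,\ y+W_{K^c}+R_{K^cK}Y^K\big).
\]
If it starts in $\R_+^K\times(0,\infty)^{K^c}$, stop it on leaving this set and continue it by an SRBM. The result is an SRBM. By (P1), $\tilde Z$ and $Z$, with their pushing processes, thus have the same law until they leave this set. It follows that $v(x')$ is admissible on $O'\times(0,\infty)^{K^c}$. Part 1 then follows from Lemma \ref{lem:adm}(2) and locality.

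For part 2, the same facts show that $u\phi$, extended by zero, is admissible for $\tilde Z$ on $O'\times\R^{K^c}$. It has compact support in $y$, and so does its datum. Hence (\ref{dynkin}) holds for $u\phi$ when $\sigma$ is the minimum of a constant and the exit time of $Z^K$ from an open set with compact closure in $O'$. The initial value $y$ enters $\tilde Z$ only as a translation. Integrating (\ref{dynkin}) over $y\in\R^{K^c}$ gives the assertion.
\end{proof}

\section{Proof of Lemma \ref{lem:pot}}\label{app:pot}

The argument applies to any closed ball $\Theta\subset G$. Let $\Theta'\subset G$ be a larger concentric closed ball, let $\tau$ be the hitting time of $\Theta$, and let $V(x)=\E_x[\tau]$. We first show that $V$ is locally bounded on $\oG$.

For $x\in G$, the law of $Z(1)$ dominates a measure with positive density on $G$. In particular, $\pi^*(\Theta)>0$. By Kac's formula, the stationary sequence $Z(0),Z(1),\dots$ has finite mean return time to $\Theta$. Hence $\E_x[V(Z(1))]<\infty$ for some $x\in\Theta$, and $V$ is finite almost everywhere in $G$. On a ball of radius at most one in $G\sm\Theta$, the function $V$ is the sum of the mean exit time and a nonnegative $\ML$-harmonic function. So $1+V$ satisfies Harnack's inequality on the concentric ball of half the radius, with a uniform constant.

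A point $x\in\{\rho\geq\delta\}$ outside the interior of $\Theta'$ is joined to a fixed point of $G\sm\Theta$ by a chain of at most $C_\delta+C|x|$ such balls. Using also the strong Markov property at the exit time from $\Theta'$, we obtain
\[
V(x)\leq C_\delta e^{c|x|}\qquad\text{on }\{\rho\geq\delta\},
\]
where $c$ does not depend on $\delta\in(0,1)$. Let $\sigma_\delta$ be the hitting time of this set. For all $x$, Lemma \ref{lem:basic}(1) gives $\P_x(\sigma_\delta>1)\leq C\delta$, and (P3) gives $\E_x\exp(2c\sup_{t\leq1}|Z(t)-x|)\leq C$. By the Cauchy--Schwarz inequality, we can choose $\delta$ so that
\[
\E_x\big[e^{c|Z(1)-x|};\,\sigma_\delta>1\big]\leq\tfrac12,\qquad x\in\oG .
\]
By the Markov property, $\E_x[\sigma_\delta]$ and $\E_x[e^{c|Z(\sigma_\delta)-x|}]$ are then bounded. Therefore $V(x)\leq\E_x[\sigma_\delta+V(Z(\sigma_\delta))]\leq Ce^{c|x|}$ on all of $\oG$.

For a starting point $z\in\Theta$, let $\tau'$ be the first return to $\Theta$ after leaving $\Theta'$, and let $Q(z,\cdot)$ be the law of $Z(\tau')$. Then $\E_z[\tau']$ is bounded on $\Theta$. By Harnack's inequality in $\Theta'$, the measures $Q(z,\cdot)$ dominate a common nonzero measure. So $Q$ has an invariant probability measure $\eta$, and $Q^n(z,\cdot)\to\eta$ in total variation at a uniform geometric rate. Let $\mu_x$ be the law of $Z(\tau)$ under $\P_x$, and define
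\[
\Pi(g,h)(x)\doteq\E_x[A_\tau(g,h)]+\sum_{n=0}^\infty\int_\Theta\E_z[A_{\tau'}(g,h)]\,(\mu_xQ^n-\eta)(dz).
\]
For any stopping time $\sigma$, splitting time into unit intervals and using Lemma \ref{lem:basic}(1) gives
\[
\E_x[A_\sigma(|g|,|h|)]\leq C\|(g,h)\|_{\oG}(1+\E_x[\sigma]).
\]
So $\Pi$ is given by measures that satisfy part 1. They have densities by Lemma \ref{lem:basic}(2). The series has the form $\E_x[\psi(Z(\tau))]$ for a bounded function $\psi$ on $\Theta$. Part 2 therefore follows from the strong Markov property.

For part 3, optional stopping gives $\E_x[A_\tau]=\mu_x(u)-u(x)$ and $\E_z[A_{\tau'}]=Qu(z)-u(z)$. The series then telescopes to $\eta(u)-\mu_x(u)$, and the total is $\eta(u)-u(x)$. \qed

\section{Proof of Proposition \ref{prop:exp}}\label{app:exp}

By Lemma \ref{lem:T}(3), it suffices to find the nonzero $K$-harmonic functions $u$ that are homogeneous of a degree $\lambda$ with $0<\re\lambda<1$. If $|K|=1$, a harmonic function is affine on $(0,\infty)$, so there are none.

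Let $|K|=2$, and use polar coordinates $(r,\varphi)$, $0\leq\varphi\leq\xi$, in the wedge. Since $u$ is harmonic in the interior, it equals $r^\lambda$ times a combination of $\cos\lambda\varphi$ and $\sin\lambda\varphi$. By Lemma \ref{lem:adm}(4), it satisfies
\[
r^{-1}\partial_\varphi u=\tan\vartheta_1\,\partial_ru\quad\text{at }\varphi=0,\qquad
-r^{-1}\partial_\varphi u=\tan\vartheta_2\,\partial_ru\quad\text{at }\varphi=\xi .
\]
The first condition makes $u$ a multiple of $u_\lambda=r^\lambda\cos(\lambda\varphi-\vartheta_1)$. The second then reads $\sin(\lambda\xi-\vartheta_1-\vartheta_2)=0$. Put $\alpha=(\vartheta_1+\vartheta_2)/\xi$. Since $|\vartheta_1+\vartheta_2|<\pi$ and $\xi<\pi$, the only possible degrees are $\alpha$ and $\alpha+\pi/\xi$.

The function $u_\alpha$ is positive away from the vertex. If $\alpha>0$, it is not harmonic, because a nonnegative local martingale that starts at zero stays there. Now suppose that $\lambda=\alpha+\pi/\xi<1$, so that $\alpha<0$. Then $u_\alpha(Z^K)$ is a positive local martingale until the vertex is reached, and $u_\alpha$ tends to infinity at the vertex. As in \cite{VW}, it follows that the vertex is not reached from any other point. So $u_\lambda$ satisfies (\ref{dynkin}) with datum zero for $x\neq0$. The same holds for $x=0$, by the strong Markov property at the hitting times of small circles. Thus $u_\lambda$ is harmonic, which proves the formula for $\theta_K$.

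Up to positive factors, the entries of $R_K$ are the inner products of the inward normals and the directions of reflection. The normals have polar angles $\pi/2$ and $\xi-\pi/2$, and the directions have polar angles $\pi/2+\vartheta_1$ and $\xi-\pi/2-\vartheta_2$. Hence $\det R_K$ has the sign of $\sin(\xi-\vartheta_1-\vartheta_2)$. Since $0<\xi-\vartheta_1-\vartheta_2<2\pi$, it is negative exactly when $\pi+\vartheta_1+\vartheta_2<\xi$. This proves part 2.

For part 3, suppose that $u$ exists. By Lemma \ref{lem:adm}(1), $|\nabla u(z)|\leq C(1+|z|)\rho_K(z)^{\beta-1}$. Since $\rho_K$ is concave and nonnegative, integration along a segment gives
\[
|u(\tilde z)-u(z)|\leq C(1+|z|)\rho_K(z)^{\beta-1}|\tilde z-z|,\qquad|\tilde z-z|\leq1 .
\]
Let $Z^x$ and $Z^0$ be copies of $Z^K$ that start from $x$ and $0$ and are driven by the same Brownian motion. By hypothesis, $|Z^x-Z^0|\leq C|x|$ on $[0,1]$. For small $x$, the martingale property gives
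\begin{align*}
|u(x)|&=\Big|\E\int_0^1\big(u(Z^x)-u(Z^0)\big)dt\Big|\\
&\leq C|x|\,\E\int_0^1(1+|Z^0|)\rho_K(Z^0)^{\beta-1}dt .
\end{align*}
The last expectation is finite, by H\"older's inequality, (P3) and Lemma \ref{lem:basic}(1). So $u(x)=O(|x|)$ near the origin. Since $\re\lambda<1$, this forces $u=0$, a contradiction. \qed

\end{document}
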